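# Absolutely continuous edge spectrum along every irrational edge of a honeycomb medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study honeycomb Schrödinger operators with a domain wall that is not parallel to any lattice vector. In the energy range of the protected edge mode, we prove that the spectrum is purely absolutely continuous and is carried by genuine edge states. No arithmetic condition is imposed on the direction. The proof turns Drouot's Dirac resolvent approximation into an exact reduction to a 2×2 quasiperiodic system. For parity-breaking walls we combine this with a new criterion for absolute continuity. The criterion also excludes singular spectrum of analytic one-frequency Schrödinger operators at almost reducible energies, for every irrational frequency and every phase.

## 1. Setting and results

Let $\Lambda$ be the equilateral lattice, with cell area 1, and write $D=-i\nabla$. Let $V$ be a honeycomb potential: smooth, real, $\Lambda$-periodic, even, and invariant under rotation by $2\pi/3$. Assume that $P_0=-\Delta+V$ has a Dirac point $(K,E_\star)$, with orthonormal Dirac eigenbasis $\phi_1,\phi_2$ [FW, Dr]. Then $K$ and $-K$ are distinct quasimomenta. By [Dr, Lemma 2.1], for $\eta\in\mathbb R^2=\mathbb C$,
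$$\big(2\langle\phi_i,\eta\cdot D\phi_j\rangle\big)_{ij}=\Gamma(\eta):=\begin{pmatrix}0&\nu_\star\eta\\ \overline{\nu_\star\eta}&0\end{pmatrix},\qquad \nu:=|\nu_\star|>0 .$$

As in [AW], we assume the *omnidirectional no-fold condition*: $E_\star$ is a Bloch eigenvalue only at the quasimomenta $\pm K$. It holds for strong binding [FLW2]. It is stable under small honeycomb perturbations, so it also holds for suitable analytic $V$.

Let $e,n$ be orthonormal and write $x=se+yn$. The edge $\mathbb Re$ is *irrational* if it contains no nonzero lattice vector. Let $\kappa$ be smooth and real, with $\kappa(\pm\infty)=\pm1$ and $\kappa',\kappa''$ bounded. For $\theta\in\mathbb R^2/\Lambda$, consider
$$H=-\Delta+V(x+\theta)+\delta\,\mathcal W_\delta\quad\text{on }L^2(\mathbb R^2).$$
We treat two kinds of wall. The functions $W,\mathbf a,a_1$ below are smooth, real and $\Lambda$-periodic.

* **(P) Parity breaking.** $\mathcal W_\delta=\kappa(\delta y)W(x+\theta)$, with $W$ odd. This is the model of [FLW1, Dr].
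* **(T) Time-reversal breaking.** $\mathcal W_\delta=\mathbf a_\delta\cdot D+D\cdot\mathbf a_\delta$, where $\mathbf a_\delta=\kappa(\delta y)\mathbf a(x+\theta)+\delta\kappa'(\delta y)a_1(x+\theta)e$ and $\mathbf a$ is odd. Here we put $W=\mathbf a\cdot D+D\cdot\mathbf a$. This case includes the model of [AW], because $\nabla\cdot f\sigma_2\nabla=\nabla^\perp f\cdot D$.

In both cases $(\langle\phi_i,W\phi_j\rangle)=\vartheta\sigma_3$ [Dr, Lemmas 2.2 and 7.3]. We assume $\vartheta\neq0$.

The operator $\nu\sigma_1D_Y+\vartheta\kappa(Y)\sigma_3$ has a simple zero mode. Let $\vartheta_1\in(0,|\vartheta|]$ be the distance from $0$ to the rest of its spectrum. Fix $0<a<\vartheta_1$ and set
$$I_\delta=[E_\star-a\delta,\,E_\star+a\delta].$$
The bulk gap has half-width $|\vartheta|\delta+o(\delta)$. If $\nu\kappa'\ge|\vartheta|(1-\kappa^2)$, for example if $\kappa=\tanh(cY)$ with $c\geq|\vartheta|/\nu$, squaring the operator shows that $\vartheta_1=|\vartheta|$. Then $I_\delta$ can be any fixed fraction of the bulk gap.

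### Previous results

For rational edges, Fefferman, Lee-Thorp and Weinstein constructed edge states [FLW1]. Drouot [Dr] and Drouot–Weinstein [DW] characterized them. These works use Floquet theory along the edge.

For irrational interfaces in other models, Hempel–Kohlmann [HK] and Gontier [Go] found spectrum in the bulk gaps, without determining its type. In lattice models, a nonzero Chern number forces some absolutely continuous edge spectrum [BW]. This does not exclude singular spectrum, and in case (P) the index vanishes.

The closest work is that of Amenoagbadji and Weinstein [AW]. They pose the problem of describing the states associated with the spectrum near $E_\star$ for irrational edges. For a model of type (T) they construct approximate edge states and prove a resolvent expansion. They also announce genuine quasiperiodic edge states at a dense set of energies, for Diophantine directions. I know of no earlier result on the spectral type in either case, or on genuine edge states in case (P).

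### New results

**Theorem 1.** *In case (P), let $V$ and $W$ be real-analytic. There is $\delta_0>0$, independent of the direction, such that the following holds for $0<\delta<\delta_0$, every irrational edge and every $\theta$.*

1. *$H$ has no singular spectrum in $I_\delta$.*
2. *$|I_\delta\setminus\sigma(H)|=o(\delta)$ as $\delta\to0$, uniformly in $e$ and $\theta$.*
3. *For almost every $E\in\sigma(H)\cap I_\delta$, the equation $Hu=Eu$ has a solution*
$$u(se+yn)=\exp\Big(i\int_0^sf(\theta+te)\,dt\Big)\,U(\theta+se,y),\qquad |U(\cdot,y)|\le Ce^{-c\delta|y|}.$$
*Here $f$ and $U(\cdot,y)$ are analytic on $\mathbb R^2/\Lambda$, and $f$ is real. The functions $u,\bar u$ form a basis of the solutions in $\bigcup_k\langle s\rangle^kL^2$.*

For Diophantine directions, solving a cohomological equation makes $f$ constant, so these edge states are quasiperiodic.

**Theorem 2.** *In case (T) there is $\delta_0>0$ such that the following holds for $0<\delta<\delta_0$, every direction and every $\theta$. The interval $I_\delta$ lies in $\sigma(H)$, and the spectrum there is purely absolutely continuous. For every $E\in I_\delta$, the solutions of $Hu=Eu$ in $\bigcup_k\langle s\rangle^kL^2$ form a two-dimensional space, and each satisfies $|u|\le Ce^{-c\delta|y|}$.*

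Neither theorem covers the energies $|E-E_\star|\geq\vartheta_1\delta$, where further channels may open.

The method also applies to
$$(H_{v,\alpha,x}u)_m=u_{m+1}+u_{m-1}+v(x+m\alpha)u_m,\qquad v:\mathbb R/\mathbb Z\to\mathbb R\ \text{analytic}.$$
An energy is *almost reducible* if analytic $PSL(2,\mathbb R)$ conjugates of its Schrödinger cocycle converge to a constant on a fixed complex strip.

**Theorem 3.** *For every irrational $\alpha$ and every $x$, the singular parts of the spectral measures of $H_{v,\alpha,x}$ vanish on the set of almost reducible energies.*

By Avila's theorems [Av2, Av3], this set contains all subcritical energies. Pure absolute continuity for all phases was known for small $v$ when $\alpha$ is Diophantine [El, AJ], or more generally not exponentially Liouville [Av1]. It was also known for the subcritical almost Mathieu operator at all $\alpha$ [Av1]. Applications to general frequencies are announced in [Av2]. I know of no proof in the literature that covers general $v$, exponentially Liouville $\alpha$ and every phase.

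### Method

Drouot's key idea is to approximate the resolvent by that of a Dirac operator, using cyclicity and averaging. In §2 we do this in spaces with exponential weights *along* the edge. The result is an exact two-dimensional space of solutions, on which translations act by a cocycle. Related center cocycles for long-range lattice operators appear in [LWYZ].

Section 3 gives a quantitative form of the KAM–Floquet scheme of Hou and You [HY]. Section 4 contains the main new argument. We magnify the family of cocycles around an arbitrary point of the spectrum, and show that a fixed fraction of the nearby spectral mass is absolutely continuous. This uses renormalization as in [AK] and a theorem of Avila, Fayad and Krikorian [AFK]. Excluding singular spectrum through positive density is in the spirit of [PR].

Throughout, $J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$ and $R_\varphi=e^{\varphi J}$. A holomorphic map is *real* if it is real at real arguments. UH means uniformly hyperbolic.

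## 2. Exact reduction to a 2×2 system

Put $\hat H=(H-E_\star)/\delta$ and $X=(S,Y)=\delta(s,y)$. Choose $a'>a$ and $\gamma>0$ with $a'+2\nu\gamma<\vartheta_1$, and let
$$z\in\mathcal U=\{|\operatorname{Re}z|<a',\ |\operatorname{Im}z|<\nu\gamma/2\}.$$
In case (P), $\theta$ ranges over a fixed small complex strip, near whose closure $V,W,\phi_j$ are holomorphic. In case (T), $\theta$ is real. In this section $o(1)$ refers to $\delta\to0$ and is uniform in $e,\theta,z$.

### 2.1. The Dirac model

Write $(\phi_1,\phi_2,\bar\phi_1,\bar\phi_2)=(e^{iK_b\cdot x}p_b)_{b=1}^4$, with $p_b$ periodic and $K_b=\pm K$. On $L^2(\mathbb R^2;\mathbb C^4)$ define
$$\mathcal D=\boldsymbol\Gamma(e)D_S+\mathcal D_\perp,\qquad \mathcal D_\perp=\boldsymbol\Gamma(n)D_Y+\kappa(Y)\mathbf m .$$
Here $\boldsymbol\Gamma=\Gamma\oplus(-\bar\Gamma)$ and $\mathbf m=\vartheta\sigma_3\oplus(\pm\vartheta\sigma_3)$, with $+$ in case (P) and $-$ in case (T).

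The kernel of $\mathcal D_\perp$ is spanned by exponentially decaying unit vectors $\zeta_+,\zeta_-$, one in each block. The matrix $\boldsymbol\Gamma(e)$ has square $\nu^2$ and anticommutes with $\mathcal D_\perp$. Hence $\boldsymbol\Gamma(e)\zeta_\pm=\nu_\pm\zeta_\pm$ with $|\nu_\pm|=\nu$. Orient $e$ so that $\nu_+=\nu$.

In case (P) the blocks are complex conjugates. We take $\zeta_-$ conjugate to $\zeta_+$, and then $\nu_-=-\nu$. In case (T), $\nu_-=+\nu$, because conjugation by $\bar\Gamma(n)$ reverses the signs of both $\sigma_3$ and $\bar\Gamma(e)$.

The functions $f_\pm=e^{izS/\nu_\pm}\zeta_\pm$ solve $(\mathcal D-z)f=0$. Fix an even $g\in C_c^\infty(\mathbb R)$ with $g\ge0$ and $\int g=1$. Take its support so small that $c(z)=\int ge^{izS/\nu}dS$ is bounded away from zero on $\mathcal U$. Define $\ell^0=(\ell^0_+,\ell^0_-)$ by
$$\ell^0_\pm f=c(z)^{-1}\int g(S)\,\langle\zeta_\pm(Y),f(X)\rangle\,dX .$$
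The following maps have uniformly bounded inverses:
$$\mathcal D-z:\ e^{\mp\gamma S}H^1\to e^{\mp\gamma S}L^2,\qquad (\mathcal D-z,\ell^0):\ \cosh(\gamma S)H^1\to\cosh(\gamma S)L^2\oplus\mathbb C^2. \tag{2.1}$$

To see this, write the weight as $e^{\lambda(S)}$. Conjugation by it adds $-i\lambda'\boldsymbol\Gamma(e)$, which preserves $\ker\mathcal D_\perp$ and its orthogonal complement. On the complement, $|\mathcal D|\ge\vartheta_1>|z|+\nu\gamma$, so a Neumann series applies. On the kernel we have the scalar operators $\nu_\pm D_S-z$. For the weights $e^{\mp\gamma S}$, the Fourier transform inverts them. For the weight $\cosh\gamma S$, integration from $S=0$ gives a bounded right inverse, and $\ell^0$ is an isomorphism on the null space $\operatorname{span}(f_+,f_-)$.

### 2.2. Transfer to $\hat H$

Define the uniformly bounded operators
$$\Psi f(x)=\delta\sum_be^{iK_b\cdot x}p_b(x+\theta)f_b(\delta x),\qquad(\Psi^\sharp u)_b(\delta x)=\delta^{-1}e^{-iK_b\cdot x}\bar p_b(x+\theta)u(x).$$
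Here $\bar p_b$ is continued analytically from real arguments. Let $\chi=\mathbf 1(|D_X|\le\delta^{-1/3})$. Then $\Psi\chi:L^2\to H^2$ is uniformly bounded, and $1-\chi=o(1)$ as a map $H^1\to L^2$.

We use the following averaging estimate. Let $p$ be a smooth periodic function multiplied by $1$ or $e^{\pm2iK\cdot x}$, with mean $\langle p\rangle$. Let $m$ be bounded and Lipschitz. Integrating each nonzero Fourier mode of $p$ by parts gives
$$\int m(X)\big(p(X/\delta)-\langle p\rangle\big)f_1f_2\,dX=O(\delta)\,\|f_1\|_{H^1}\|f_2\|_{H^1}. \tag{2.2}$$

**Lemma 4.** *Let $\mathcal R_\delta=\delta(-\Delta+V(\cdot+\theta)-E_\star-i\delta)^{-1}$ and $\mathcal R_0=(\boldsymbol\Gamma(D_X)-i)^{-1}$. Then $\mathcal R_\delta=\Psi\chi\mathcal R_0\chi\Psi^\sharp+o(1)$ as a map $L^2\to H^2$.*

*Proof.* The Bloch fibres $(D+\xi)^2+V(\cdot+\theta)$ have compact resolvent and are unitarily equivalent for real $\theta$. By analytic perturbation theory, their spectra do not depend on $\theta$ in the strip, and their eigenprojections continue analytically. So, by the no-fold condition, the fibre resolvent is $O(1)$ outside any fixed neighbourhood of $\pm K$.

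For $\xi=K+\eta$ with $\eta$ small, decompose using the eigenprojection at $K$. The off-diagonal blocks are $O(|\eta|)$, and the complementary block has a bounded inverse. The Schur complement is $\Gamma(\eta)-i\delta+O(|\eta|^2)$. Since $\|(\Gamma(\eta)-i\delta)^{-1}\|\le C/(|\eta|+\delta)$, the fibre resolvent equals $(\Gamma(\eta)-i\delta)^{-1}\oplus0$ up to $O_{L^2\to H^2}(1)$. The same holds at $-K$, with $-\bar\Gamma$ in place of $\Gamma$.

Multiply by $\delta$. The fibres with $|\eta|>\delta^{2/3}$ contribute $O(\delta^{1/3})$. The direct integral of the remaining leading terms is $\Psi\chi\mathcal R_0\chi\Psi^\sharp$. ∎

**Proposition 5.** *Let $\ell=\ell^0\Psi^\sharp$. For small $\delta$, the maps*
$$\hat H-z:\ e^{\mp\gamma\delta s}H^2\to e^{\mp\gamma\delta s}L^2,\qquad(\hat H-z,\ell):\ \cosh(\gamma\delta s)H^2\to\cosh(\gamma\delta s)L^2\oplus\mathbb C^2$$
*have uniformly bounded inverses. These are holomorphic in $z$, and in case (P) also in $\theta$. Let $u_\pm$ solve $(\hat H-z)u=0$ with $\ell u_+=(1,0)$ and $\ell u_-=(0,1)$. Then, for some $c>0$,*
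$$\Big\|\frac{u_\pm-\Psi f_\pm}{\cosh\gamma\delta s}\Big\|_{H^1}=o(1),\qquad\Big\|\frac{e^{c\langle\delta y\rangle}u_\pm}{\cosh\gamma\delta s}\Big\|_{H^2}\le C. \tag{2.3}$$

*Proof.* We treat the second map. For the first, omit $\ell$ and $\ell^0$. After conjugation by $e^\lambda$, the operators $\hat H-z$ and $\mathcal D-z$ become $\mathcal R_\delta^{-1}+K_\delta$ and $\mathcal R_0^{-1}+K_0$, where
$$K_\delta=\mathcal W_\delta-2i\lambda'(\delta s)D_s-z+i+O_{H^1\to L^2}(\delta),\qquad K_0=\kappa\mathbf m-i\lambda'\boldsymbol\Gamma(e)-z+i.$$
Put $\mathcal A=K_\delta\Psi\chi\mathcal R_0$, $\mathcal B=\chi\Psi^\sharp$ and $l=\ell^0e^\lambda\mathcal R_0$. Lemma 4 and (2.2) give, in operator norm,
$$(\mathcal R_\delta^{-1}+K_\delta,\ \ell e^\lambda)\,\mathcal R_\delta=(1+\mathcal{AB},\ l\mathcal B)+o(1),\qquad\mathcal{BA}=K_0\mathcal R_0+o(1).$$
By (2.1), the map $(1+\mathcal{BA},\,l)$ therefore has a uniformly bounded inverse. The substitutions $w=\mathcal Bv$ and $v=f-\mathcal Aw$ identify the solutions of the two systems
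$$(1+\mathcal{AB})v=f,\quad l\mathcal Bv=d\qquad\text{and}\qquad(1+\mathcal{BA})w=\mathcal Bf,\quad lw=d.$$
This proves uniform invertibility, and holomorphy follows.

For $f=0$, the conjugated solution is $\mathcal R_\delta v=\Psi\chi\mathcal R_0w+o(1)$, and $\mathcal R_0w$ is $o(1)$-close in $H^1$ to the solution of the model problem. This gives the first estimate in (2.3).

Replacing $\lambda$ by $\lambda-c\langle Y\rangle$ changes the conjugated map $H^2\to L^2\oplus\mathbb C^2$ by $O(c)$. For small $c$ the map remains invertible, and uniqueness gives the second estimate. ∎

We denote by $G_\pm(z)$ the inverse of $\hat H-z$ on $e^{\mp\gamma\delta s}L^2$.

### 2.3. The cocycle

Write $\mathbf u^\theta=(u_+,u_-)$. Translation by $te$ maps solutions with phase $\theta$ to solutions with phase $\theta+te$. This defines a 2×2 cocycle $T_t(\theta,z)$ through
$$\mathbf u^\theta(x+te)=\mathbf u^{\theta+te}(x)\,T_t(\theta,z). \tag{2.4}$$
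A change of variables gives
$$\ell_\pm^{\theta+te}\big(u(\cdot+te)\big)=e^{\pm itK\cdot e}\,c(z)^{-1}\int g(S-\delta t)\,\langle\zeta_\pm,\Psi^\sharp u\rangle\,dX .$$
By (2.2) and (2.3), for $|t|\le C/\delta$,
$$T_t=\operatorname{diag}\big(e^{it(\pm K\cdot e+\delta z/\nu_\pm)}\big)+o(1),\qquad\partial_tT_t|_{t=0}=\operatorname{diag}(\pm iK\cdot e)+O(\delta). \tag{2.5}$$

By (2.3) and (2.4), the $H^2$ norm of $\mathbf u^\theta v$ on the slab $|s-t|<1$ is at most $C|T_tv|$. Moreover $|\mathbf u^\theta v|\le C|T_sv|e^{-c\delta|y|}$ pointwise. If $z$ is real and $T_t$ is bounded, cutting off a solution to $|s|\lesssim R$ with $R\to\infty$ gives a Weyl sequence. Thus
$$\sup_t\|T_t(\theta,z)\|<\infty\quad\Longrightarrow\quad z\in\sigma(\hat H). \tag{2.6}$$
By elliptic regularity, every solution in $\langle s\rangle^kL^2$ is of the form $\mathbf u^\theta v$.

**Proof of Theorem 2.** For real $z$, the current
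$$j(u)=2\delta^{-1}\operatorname{Re}\int\bar u\,(D_s+\delta\,\mathbf a_\delta\cdot e)u\,dy$$
of a solution does not depend on $s$. Average it against $\delta g(\delta s)\,ds$ and use (2.2), (2.3) and $\nu_\pm=\nu$. This gives $j(\mathbf u^\theta v)=(\nu+o(1))|v|^2$. Hence $|T_tv|\asymp|v|$ for all $t$. The statement about solutions follows, and (2.6) gives $I_\delta\subset\sigma(H)$.

Let $f\in C_c^\infty$. Then $G_+f-G_-f=\mathbf u^\theta d$ for some $d\in\mathbb C^2$. If $z\in\mathcal U$ and $\operatorname{Im}z>\nu\gamma/4$, then $T_{1/\delta}$ is a strict contraction by (2.5). So $G_-f$ decays at $s=+\infty$ as well as at $s=-\infty$, and it equals $(\hat H-z)^{-1}f$. By the identity theorem,
$$\langle f,(\hat H-z)^{-1}f\rangle=\langle f,G_-(z)f\rangle$$
on the whole upper half of $\mathcal U$. The right side is holomorphic on $\mathcal U$, so the spectral measure of $f$ has an analytic density on $(-a',a')$. ∎

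### 2.4. Case (P): real structure and the resolvent

The Wronskian $\mathrm w(u,v)=\delta^{-1}\int(u\,\partial_sv-v\,\partial_su)\,dy$ of two solutions does not depend on $s$. Averaging as above gives $\mathrm w(u_+,u_-)=-i\nu+o(1)$.

For real $\theta,z$ we have $u_-=\bar u_+$. From now on, $\mathbf u=(u_1,u_2)$ denotes the real basis $(u_++u_-,\ i(u_+-u_-))$, multiplied by the holomorphic factor $1+o(1)$ that makes $\mathrm w(u_1,u_2)=-2\nu$. In this basis $T_t$ is real and has determinant 1. On a slightly smaller strip, (2.5) and Cauchy's estimates give
$$T_t=R_{t(K\cdot e+\delta z/\nu)}+o(1)\quad(|t|\le C/\delta),\qquad\partial_tT_t|_{t=0}=(K\cdot e)J+o(1). \tag{2.7}$$

For any $SL(2,\mathbb C)$ cocycle with a fixed base point, call $z$ *split* if $\mathbb C^2$ is the direct sum of a line that decays exponentially in forward time and a line that decays exponentially in backward time. Let $P$ be the projection onto the first line along the second, and set
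$$\mathcal M(z)=(2P-1)J.$$
If $P=gP'g^{-1}$ with $\det g=1$, then $\mathcal M=g\mathcal M'g^T$.

**Lemma 6.** *Let $\theta$ and $f\in C_c^\infty$ be real. There are real holomorphic maps $F_0:\mathcal U\to\mathbb C$ and $b:\mathcal U\to\mathbb C^2$ such that, at every split $z\in\mathcal U\setminus\mathbb R$,*
$$\langle f,(\hat H-z)^{-1}f\rangle=F_0(z)+\tfrac1{4\nu}\,b(z)^T\mathcal M(z)\,b(z). \tag{2.8}$$
*If the cocycle is UH at a real $z\in\mathcal U$, then $z\notin\sigma(\hat H)$.*

*Proof.* Put $b_k=\int u_kf\,dx$ and write $G_+f-G_-f=\mathbf ud$. We have $\partial_s\mathrm w(u_k,G_\pm f)=-\int u_kf\,dy$. The function $\mathrm w(u_k,G_\pm f)$ is integrable and eventually constant as $s\to\pm\infty$, so it vanishes there. Therefore $\mathrm w(u_k,\mathbf ud)=b_k$, which means $d=-Jb/(2\nu)$.

The function $G_+f-\mathbf uPd=G_-f+\mathbf u(1-P)d$ decays at both ends, so it equals $(\hat H-z)^{-1}f$. Averaging the two expressions gives (2.8), with $F_0=\frac12\int f\,(G_++G_-)f\,dx$.

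Near a real UH point, $P$ is continuous in $z$ and real for real $z$. So the imaginary part of (2.8) tends to zero on a real neighbourhood that does not depend on $f$. ∎

## 3. Quantitative almost reducibility

Sections 3 and 4 are purely dynamical, and their notation is independent of §2. Let $\alpha\in(0,1)$ be irrational, $\omega=(\alpha,1)$ and $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. A map $A:\mathbb T^2\to sl(2,\mathbb R)$ generates a flow by $\partial_tT_t=A(\theta+t\omega)T_t$.

A *conjugacy* is a real holomorphic $SL_2$-valued map $B$ with $B(\theta+m)=\pm B(\theta)$ for $m\in\mathbb Z^2$. It replaces $A$ by $A^B=B^{-1}AB-B^{-1}\partial_\omega B$. We write $\|\cdot\|_h$ for the supremum norm on $|\operatorname{Im}\theta_j|\le h$, and $|F|_h=\sum_k\|\hat F_k\|e^{2\pi h|k|}$ with $|k|=|k_1|+|k_2|$.

For consecutive convergents $p_-/q_-$ and $p/q$ of $\alpha$, put $k_-=(q_-,-p_-)$ and $\beta=k_-\cdot\omega$. Then
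$$\tfrac1{2q}<|\beta|<\tfrac1q,\qquad|k\cdot\omega|>\tfrac1{2q}\quad\text{for }0<|k|<q. \tag{3.1}$$

**Proposition 7.** *For each $h_0\in(0,1]$ there is $\varepsilon_0(h_0)>0$ with the following property. Let $A=\pi\rho_0J+F$, with $\rho_0\in\mathbb R$ and $|F|_{h_0}\le\varepsilon_0$, and suppose its flow is not UH. Then there is a sequence of quadruples $(B,A_*,q,L)$, where $B$ is a conjugacy, $A_*\in sl(2,\mathbb R)$, $q$ is a denominator of $\alpha$ and $L\to\infty$, such that:*

* (a) $\|A^B-A_*\|_{h_0/2}\le e^{-L}$;
* (b) $q+\|B\|_{h_0/2}+\|A_*\|\le e^{o(L)}$ *and* $L=o(q)$;
* (c) $A_*^2=-\pi^2\rho^2$ *with $\rho$ real, and* $|k\cdot\omega|,\ |k\cdot\omega\pm\rho|\ge\frac1{8q}$ *for* $0<|k|\le L$.

*Proof.* Steps 1–4 describe one stage of an iteration. It starts from $\pi\rho J+F$, with $|F|_h\le\varepsilon$ and $h\in[h_0/2,h_0]$. Set
$$\eta=\varepsilon^{1/3},\qquad\sigma=\varepsilon^{1/48},\qquad q_-\le\varepsilon^{-1/4}<q .$$

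*Step 1: removing nonresonant modes.* In the eigenbasis of $J$, write $F=\begin{pmatrix}if&g\\\bar g&-if\end{pmatrix}$ with $f$ real. Call a mode $k$ of $f$ *resonant* if $|k\cdot\omega|<\eta$, and a mode $k$ of $g$ *resonant* if $|k\cdot\omega-\rho|<\eta$. Let $\Pi$ project onto the nonresonant modes. On its range, $\mathfrak D=\partial_\omega-\operatorname{ad}(\pi\rho J)$ has an inverse of norm $O(1/\eta)$. With $Y=\mathfrak D^{-1}Z$, the map
$$Z\mapsto\Pi\Big[e^{-Y}Fe^Y-\int_0^1\big(e^{-tY}Ze^{tY}-Z\big)\,dt\Big]$$
is a contraction of a ball $|Z|_h\le C\varepsilon$. At its fixed point, $e^Y$ conjugates the system to $\pi\rho J+F_1$, where $F_1$ has only resonant modes and $|F_1|_h\le C\varepsilon$.

*Step 2: truncation.* Suppose $|k|\le q/2$ and $|k\cdot\omega|<2\eta$. Then $|\det(k,k_-)|=|k_1\beta-q_-\,k\cdot\omega|<1$, so $k\in\mathbb Zk_-$. We distinguish two cases.

* *Case A:* no mode of $g$ with $|k|\le\sigma^2q$ is resonant. Put $N=\sigma^2q$.
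* *Case B:* there is such a resonant mode $k_*$. Put $N=q/4$.

Let $L=\sigma N$, and let $F_2$ be the part of $F_1$ with $|k|\le N$. Then $|F_1-F_2|_{h-\sigma}\le e^{-2\pi L}$. The diagonal modes of $F_2$ lie in $\mathbb Zk_-$. Its $g$-modes are absent in Case A, and lie in $k_*+\mathbb Zk_-$ in Case B. We also have
$$\sigma^3q\le L\le\sigma q,\qquad\eta q_-q\le\sigma^4q\le\sigma L,\qquad q^{2/3}\le\sigma^4q, \tag{3.2}$$
and $|k_*|\le4\sigma L$ in Case B.

*Step 3: solving the truncated system.* We claim that a conjugacy $B_2$ with $\|B_2\|_h\le e^{C\sigma L}$ takes $\pi\rho J+F_2$ to a constant $A_*$.

In Case A, solve $\partial_\omega\varphi=f-\hat f_0$ and take $B_2=R_\varphi$. By (3.1), $|\varphi|_h\le C\varepsilon q$. Here $\|A_*\|\le\pi|\rho|+C\varepsilon$.

In Case B, $R_{\pi k_*\cdot\theta}$ conjugates the system to $Q(k_-\cdot\theta)$, where $Q$ is 1-periodic and $O(\eta)$ on $\mathbb R$. Let $\beta Z'=QZ$ with $Z(0)=1$. Write $Z(1)=\pm e^X$ with $X\in sl(2,\mathbb R)$, choosing the sign so that the eigenvalues $\pm\mu$ of $X$ satisfy $\mu\in[0,\infty)\cup i[0,\pi/2]$. The bound $\|Z(1)-1\|\le e^{C\eta q}-1$ gives $|\mu|\le C\eta q$ and $\|X\|\le Ce^{C\eta q}$. By Floquet theory we may take
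$$B_2(\theta)=R_{\pi k_*\cdot\theta}\,Z(k_-\cdot\theta)\,e^{-(k_-\cdot\theta)X},\qquad A_*=\beta X.$$

To estimate $B_2$, translate $\theta$ by $\mathbb Z^2$ so that $\operatorname{Re}k_-\cdot\theta\in[0,1]$. Then $|k_-\cdot\theta|\le3q_-$, and the last factor is controlled by $\|e^{xX}\|\le e^{|x\mu|}(1+|x|\,\|X\|)$. Along $\theta(t)=\operatorname{Re}\theta+it\operatorname{Im}\theta$, the product of the first two factors solves a linear equation with coefficient
$$i\pi(k_*\cdot\operatorname{Im}\theta)J+i\beta^{-1}(k_-\cdot\operatorname{Im}\theta)\big[\pi(\rho-k_*\cdot\omega)J+F_2(\theta(t))\big]=O(|k_*|+\eta q_-q).$$
Now (3.2) proves the claim, and it also gives $\|A_*\|\le e^{C\sigma L}$.

In both cases, $e^YB_2$ conjugates the full system to $A_*+F_*$ with $|F_*|_{h-2\sigma}\le e^{-6L}$.

*Step 4: the constant part.* A rotation brings $A_*$ to the form $\begin{pmatrix}0&b\\c&0\end{pmatrix}$ with $|b|\ge|c|$. Given $\tau>0$, there is a diagonal conjugation of squared norm at most $1+|b|/\tau$ with the following effect. If $|bc|\ge\tau^2$, it makes $|b|=|c|$. If $|bc|<\tau^2$, it makes $|b|,|c|\le\tau$.

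Take $\tau=e^{-2L}$. If $bc\ge\tau^2$, we obtain a symmetric matrix with eigenvalues of modulus at least $e^{-2L}$, plus an error $O(e^{-3L})$. By the cone criterion this is UH, a contradiction. If $0<bc<\tau^2$, we move the entry $c$ into $F_*$ and do not conjugate. We may therefore assume
$$\det A_*\ge0,\qquad|F_*|_{h-2\sigma}\le e^{-L}. \tag{3.3}$$

To start the next stage, conjugate with $\tau=e^{-L/3}$. This gives $\pi\rho'J+F'$, with $\pi|\rho'|\le\|A_*\|$ and $|F'|_{h-2\sigma}\le\varepsilon':=e^{-L/4}$. In Case A no conjugation is needed.

*Step 5: iteration.* We have $L\ge\varepsilon^{-3/16}$, so the losses $2\sigma$ sum to less than $h_0/2$ when $\varepsilon_0$ is small. The product of all conjugacies from earlier stages has norm at most $\varepsilon^{-C}\le q^{4C}$. Thus the systems (3.3) satisfy (a), (b) and $A_*^2=-\pi^2\rho^2$ with $\rho$ real.

It remains to arrange nonresonance. If $|\rho|\le1/(4q)$, it follows from (3.1). Otherwise, conjugate $A_*$ to $\pi\rho J$, with the appropriate sign of $\rho$, at cost $e^{o(L)}$. Choose $L'=o(L)$ so that the bounds in (b) are still $e^{o(L')}$. If (c) holds with $L'$, replace $L$ by $L'$. If not, conjugate by $R_{\pi k\cdot\theta}$ for an offending $k$ with $|k|\le L'$. This costs $e^{o(L)}$ and makes $|\rho|<1/(8q)$. Then replace $L$ by $L/2$. ∎

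## 4. A criterion for absolute continuity

We now consider cocycles $\mathbf A(x,z)$ over $x\mapsto x+\alpha$ on $\mathbb R/\mathbb Z$, with iterates $\mathbf A_m$ and base point $x=0$. We use the following result.

**Theorem** ([AFK, Theorem 1.3]). *Let $\mathcal Q_\alpha(\epsilon)$ be the set of $\varrho\in\mathbb R/\mathbb Z$ such that $\|2q_i\varrho\|_{\mathbb R/\mathbb Z}>\epsilon\max(q_{i+1}^{-1/4},q_i^{-1})$ for all denominators $q_i$ of $\alpha$. Given $\epsilon,h>0$, there is $\epsilon'>0$, independent of the irrational $\alpha$, with the following property. Suppose a real holomorphic $SL_2$ cocycle is $\epsilon'$-close to a constant rotation on $|\operatorname{Im}x|<h$, and its fibred rotation number lies in $\mathcal Q_\alpha(\epsilon)$. Then it is conjugate to a cocycle of rotations by a real-analytic $B$ with $\|B-1\|<\epsilon$.*

Since the $q_i$ grow at least geometrically, the complement of $\mathcal Q_\alpha(\epsilon)$ has measure at most $C\epsilon$, with $C$ absolute.

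**Lemma 8.** *Let $\varphi$ be real holomorphic on a neighbourhood $\Omega$ of a compact interval $I$, with $\varphi'>0$ on $I$. Let $\hat A_j(y,w)$ be real holomorphic $SL_2$ cocycles over arbitrary irrational rotations. Suppose that $\hat A_j-R_{c_j+\varphi(w)}\to0$ uniformly on $\{|\operatorname{Im}y|<h\}\times\Omega$, with $c_j$ real. Then there are Borel sets $\mathcal G_j\subset I$ with $|I\setminus\mathcal G_j|\to0$ such that:*

* (a) *For $w\in\mathcal G_j$, the cocycle is analytically conjugate to rotations.*
* (b) *For each $\epsilon_1>0$ there is $\eta_0>0$ such that, for large $j$, $w\in\mathcal G_j$ and $0<\eta\le\eta_0$, the point $w+i\eta$ is split and $\|\mathcal M(w+i\eta)-i\|\le\epsilon_1$.*

*Proof.* The lifted rotation number $\varrho_j(w)$ is continuous, and $2\pi\varrho_j=c_j+\varphi+o(1)$. Let $\epsilon_j\to0$ so slowly that the theorem applies, and put $\mathcal G_j=\{w\in I:\varrho_j(w)\in\mathcal Q_{\alpha_j}(\epsilon_j)\}$. This gives (a).

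Fix $w\in\mathcal G_j$, and conjugate the whole family by the conjugacy obtained at $w$. By Cauchy's estimates, the cocycle at $w+\Delta$ becomes
$$R_{\psi(y)}\big(1+\Delta(\varphi'(w)J+o(1))+O(\Delta^2)\big), \tag{4.1}$$
with $\psi$ real and with uniform errors.

For real $\Delta$, (4.1) bounds the derivates of $2\pi\varrho_j$ at $w$ by $\varphi'(w)+o(1)$. Hence $|2\pi\varrho_j(\mathcal G_j)|\le\int_{\mathcal G_j}\varphi'+o(1)$. On the other hand, the intermediate value theorem gives $|2\pi\varrho_j(\mathcal G_j)|\ge\int_I\varphi'-o(1)$. So $|I\setminus\mathcal G_j|\to0$.

For $\Delta=i\eta$, work in the eigenbasis of $J$. There (4.1) is a diagonal unitary matrix times
$$\operatorname{diag}(1-\eta\varphi',\,1+\eta\varphi')+\eta\,\big(o(1)+O(\eta)\big).$$
The cone criterion gives stable and unstable lines within $o(1)+O(\eta)$ of the axes. Thus $P$ is close to $(1-iJ)/2$, and $\mathcal M$ is close to $i$. ∎

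Let $\mathbf A(x,z)$ be real, holomorphic and $SL_2$-valued near $\mathbb R/\mathbb Z\times\{z_0\}$, with $z_0$ real. We make two assumptions.

* **(N)** $\mathbf A(x,z_0)=T_1((x,0))$ for a flow that satisfies the hypotheses of Proposition 7.
* **(M)** For some $m_0$, the symmetric matrices $\mathsf P_m=J^{-1}\mathbf A_m^{-1}\partial_z\mathbf A_m$ are positive definite for $m_0\le m<2m_0$, all real $x$ and $z=z_0$.

We have $\mathsf P_{m+l}(x)=\mathsf P_m(x)+\mathbf A_m(x)^T\mathsf P_l(x+m\alpha)\mathbf A_m(x)$. So (M) implies, for real $x$ and real $z$ near $z_0$,
$$\mathsf P_m\ge c\sum_{0\le i<m}\mathbf A_i^T\mathbf A_i\qquad(m\ge m_0). \tag{4.2}$$

**Proposition 9.** *Assume (N) and (M). There are a constant $C$, a sequence $r\to0$, matrices $g_r\in SL(2,\mathbb R)$ with $r\|g_r\|^2\le C$, and Borel sets $\mathcal E_r\subset[z_0-Cr,z_0+Cr]$ with $|\mathcal E_r|\ge r/C$, such that for every $\lambda\in\mathcal E_r$:*

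* (a) *$\mathbf A(\cdot,\lambda)$ has a real-analytic invariant section $\mathbb R/\mathbb Z\to\mathbb H$, where $\mathbb H$ is the upper half-plane.*
* (b) *For $0<\eta\le r/C$, the point $\lambda+i\eta$ is split, and $\mathcal M(\lambda+i\eta)=g_r(i+\mathsf E)g_r^T$ with $\|\mathsf E\|\le\frac12$.*

*Proof.* We work along the sequence of Proposition 7. All constants are uniform along it.

*Step 1: the scale $r$.* The Fourier modes of $B$ lie in a coset of $\mathbb Z^2$. Let $B_L$ be the truncation to $|k|\le L/2$, so that $\|B-B_L\|_{h_0/4}\le e^{-cL}$. Consider the positive quadratic form
$$\mathfrak g(v)=\int_{-q}^q\int_{\mathbb T^2}|B_L(\theta)e^{tA_*}v|^2\,d\theta\,dt .$$
Its eigenvalues lie between $e^{-o(L)}$ and $e^{o(L)}$. After a constant real conjugation of norm $e^{o(L)}$, we may therefore assume
$$\mathfrak g(v)=|v|^2/r .$$
This defines $r$. Since $\det B_L=1+o(1)$, we have $r\le C/q$.

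Every solution of $\xi''=-\pi^2\rho^2\xi$ satisfies
$$|\xi(t)|^2\le C(1+|t|/q)^2\,q^{-1}\int_{-q}^q|\xi|^2 ,$$
with $C$ absolute. It suffices to check this for $\cos\pi\rho t$ and $(\sin\pi\rho t)/\rho$, which are orthogonal on $[-q,q]$. Applying it to the components of $B_L(\theta)e^{tA_*}v$ gives
$$rq\int_{\mathbb T^2}|B_Le^{tA_*}v|^2d\theta\le C(1+|t|/q)^2|v|^2,\qquad\|e^{tA_*}\|\le C(1+|t|/q). \tag{4.3}$$
The second bound follows by integrating the first over $[t-q,t+q]$.

*Step 2: estimates along each orbit.* Fix a Schwartz function $\chi>0$ whose Fourier transform $\int\chi(t)e^{-2\pi i\xi t}dt$ is supported in $(-\frac18,\frac18)$. Expand $B_L$ in its Fourier series. In $|B_L(\theta+t\omega)e^{tA_*}v|^2$, each term with $k\ne k'$ is a polynomial in $t$ times an exponential of frequency $(k-k')\cdot\omega$ or $(k-k')\cdot\omega\pm\rho$. By Proposition 7(c), these terms integrate to zero against $\chi(t/q)$. So, exactly,
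$$\int\chi(t/q)\,|B_L(\theta+t\omega)e^{tA_*}v|^2dt=\sum_{|k|\le L/2}|e^{2\pi ik\cdot\theta}|^2\int\chi(t/q)\,|\hat B_ke^{tA_*}v|^2dt .$$
For $|\operatorname{Im}\theta_j|\le1/L$, Parseval's identity and (4.3) show that the right side is $\asymp|v|^2/r$.

Shift $\theta$ and $v$ along the orbit and use (4.3). The unweighted integral over $[mq,(m+1)q]$ is then at most $C(1+m^2)|v|^2/r$. Since $\chi$ decays rapidly, a bounded number of these intervals carries half of the weighted integral. After one more shift, we find a fixed integer $M$ such that
$$r\int_0^{Mq}|B_L(\theta+t\omega)e^{tA_*}v|^2dt\asymp|v|^2 .$$

By Gronwall's inequality, the flow of $A^B$ equals $e^{tA_*}+O(e^{-cL})$ for $0\le t\le Mq$. Write $B(x)=B((x,0))$ and $U_m(x)=\mathbf A_m(x,z_0)B(x)$. Since the generator $A$ is bounded, we may pass from integrals to sums:
$$r\sum_{0\le m<Mq}|U_m(x)v|^2\asymp|v|^2\qquad(|\operatorname{Im}x|\le1/L). \tag{4.4}$$

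*Step 3: magnification.* Put $\mathcal T_m(x,w)=B(x+m\alpha)^{-1}\mathbf A_m(x,z_0+rw)B(x)$. Variation of constants gives
$$\mathcal T_m(x,w)=\mathcal T_m(x,0)\prod_{i<m}\big(1+U_i^{-1}\,O(r|w|)\,U_i\big).$$
Since $\|U_i^{-1}\|=\|U_i\|$, (4.3) and (4.4) yield
$$\|\mathcal T_m(x,w)\|\le Ce^{C|w|}\qquad(0\le m\le Mq,\ \ |\operatorname{Im}x|\le1/L,\ \ r|w|\le c). \tag{4.5}$$

Let $\hat\alpha=(q\alpha-p)/\beta$, an irrational number in $(-1,0)$. Define
$$\Phi_-(y,w)=\mathcal T_{q_-}(\beta y,w),\qquad\Phi_+(y,w)=\mathcal T_q(\beta y,w).$$
These are commuting cocycles over $y\mapsto y+1$ and $y\mapsto y+\hat\alpha$:
$$\Phi_+(y+1)\Phi_-(y)=\Phi_-(y+\hat\alpha)\Phi_+(y). \tag{4.6}$$
They obey (4.5) on $|\operatorname{Im}y|\le q/L$, and $q/L\to\infty$. By the theorems of Montel and Liouville, a subsequence converges locally uniformly to entire functions $\Phi^\infty_\pm(w)$ that **do not depend on $y$**. The two limits commute. We may also assume $\hat\alpha\to\hat\alpha_\infty\le0$.

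*Step 4: the limit is elliptic somewhere.* Let $E(w)=\Phi_+^\infty(w)^M$. Since $\det A_*\ge0$, we have $|\operatorname{tr}E(0)|\le2$. By (4.2) and the lower bound in (4.4), $E'(0)=E(0)J\mathsf P$ with $\mathsf P>0$.

If $E(0)=\pm1$, then $\operatorname{tr}E(w)=\pm(2-w^2\det\mathsf P+O(w^3))$. Otherwise the symmetric part of $E(0)J$ is semidefinite and nonzero, so $\operatorname{tr}E'(0)\ne0$. In both cases $\operatorname{tr}E$ is nonconstant and takes values in $(-2,2)$ at some real points. Hence there is a real $w_1$ at which $\Phi_+^\infty$ is elliptic and its trace has nonzero derivative.

Near $w_1$ we can therefore write
$$\Phi_\pm^\infty=SR_{\varphi_\pm}S^{-1},$$
where $S(w)\in SL_2$ and $\varphi_\pm(w)$ are real holomorphic, and $\varphi_+'(w_1)\ne0$. By (4.2), the matrices $\mathsf P_\pm=J^{-1}(\Phi^\infty_\pm)^{-1}\partial_w\Phi_\pm^\infty$ are nonnegative for real $w$. Differentiation gives $2\varphi_\pm'=\operatorname{tr}(S^T\mathsf P_\pm S)\ge0$. So $\varphi=\varphi_+-\hat\alpha_\infty\varphi_-$ satisfies $\varphi'(w_1)>0$.

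*Step 5: normalization.* Let $\Phi_-^{(m)}$ denote the iterates of $\Phi_-$ over $y\mapsto y+1$. For $w$ near $w_1$, set
$$\mathcal N(y,w)=\sum_{m\in\mathbb Z}e^{-(y+m)^2}\,\Phi_-^{(m)}(y,w)^{-1}\,S\,R_{(y+m)\varphi_-}.$$
The series converges by (4.5), and $\mathcal N(y+1)=\Phi_-(y)\mathcal N(y)$. By dominated convergence, $\mathcal N\to\Theta(y)SR_{y\varphi_-}$ locally uniformly, where $\Theta(y)=\sum_me^{-(y+m)^2}$. Fix a closed strip about $\mathbb R$ on which $\Theta$ has no zeros. Dividing by the 1-periodic function $\sqrt{\det\mathcal N}$, we may assume $\det\mathcal N=1$ and $\mathcal N\to SR_{y\varphi_-}$.

By (4.6), the map
$$\hat A(y,w)=\mathcal N(y+\hat\alpha,w)^{-1}\,\Phi_+(y,w)\,\mathcal N(y,w)$$
is 1-periodic in $y$. It converges to $R_{\varphi(w)}$ uniformly on the strip. Apply Lemma 8 on a small fixed interval about $w_1$, and let $\mathcal G$ be the resulting set. Put
$$\mathcal E_r=z_0+r\mathcal G,\qquad g_r=B(0)S(w_1).$$
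The term $m=0$ in (4.4) gives $r\|g_r\|^2\le C$.

*Step 6: return to $\mathbf A$.* For $w\in\mathcal G$, the cocycle $\hat A$ has an analytic periodic invariant section $\hat m$ with values in $\mathbb H$. Then $\mathcal N(y)\cdot\hat m(y)$ is invariant under both $\Phi_-$ and $\Phi_+$. The vectors $(p_-,q_-)$ and $(p,q)$ generate $\mathbb Z^2$. So, as a function of $x=\beta y$, this section is 1-periodic and invariant under $\mathcal T_1$. Applying $B(x)$ proves (a).

For (b), given $m\in\mathbb Z$, choose $m'\in\mathbb Z$ with $y_m=m\hat\alpha+m'\in[0,1)$. The times $t_m=mq+m'q_-$ increase, with gaps at most $2q$, and
$$\mathcal T_{t_m}(0,w)\,\mathcal N(0,w)=\mathcal N(y_m,w)\,\hat A_m(0,w).$$
So $B(0)\mathcal N(0,w)$ carries a splitting for $\hat A$ to a splitting for $\mathbf A$. Finally, $S(w_1)^{-1}\mathcal N(0,w)$ is as close to $1$ as we wish, far along the sequence, if the neighbourhood of $w_1$ is small. Thus (b) follows from Lemma 8(b). ∎

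**Corollary 10.** *Let $\mu$ be a finite positive measure with Stieltjes transform $F$. Let $Z$ be a set of real points $z_0$, each with the following property. There is a family satisfying (N) and (M) at $z_0$ such that*
$$F=F_0+c_0\,b^T\mathcal Mb$$
*at all split points of the upper half-plane near $z_0$, where $F_0$ and $b$ are holomorphic near $z_0$, $b(z_0)$ is real and $c_0\in\mathbb R\setminus\{0\}$. Then $Z$ is null for the singular part $\mu_s$.*

*Proof.* Fix $z_0\in Z$. In the notation of Proposition 9, put $I_r=[z_0-Cr,z_0+Cr]$ and $v=g_r^Tb(z_0)\in\mathbb R^2$. For $z-z_0=O(r)$ we have $g_r^Tb(z)=v+O(\sqrt r)$. So, at the points $\lambda+i\eta$ of Proposition 9(b),
$$c|v|^2-C\le\operatorname{Im}F(\lambda+i\eta)\le C(1+|v|^2).$$
The upper bound with $\eta\asymp r$ gives $\mu(I_r)\le Cr(1+|v|^2)$. The lower bound with $\eta\to0$, integrated over $\mathcal E_r$, gives $\mu_{ac}(I_r)\ge cr|v|^2-Cr$. Therefore
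$$\mu(I_r)\le C\big(\mu_{ac}(I_r)+|I_r|\big)$$
along a sequence $r\to0$. But by the differentiation theorem for mutually singular measures, $\mu_s(I_r)/(\mu_{ac}(I_r)+|I_r|)\to\infty$ at $\mu_s$-almost every $z_0$. ∎

## 5. Proofs of Theorems 1 and 3

**Proof of Theorem 1.** Fix a real $\theta$. Choose the order and signs of the standard generators of $\Lambda$ so that $\tau e$ has coordinates $(\alpha,1)$, with $\alpha\in(0,1)$ and $\tau>0$. Then $\alpha$ is irrational, and $\tau$ is bounded above and below uniformly in $e$. Put
$$\mathbf A(x,z)=T_\tau(\theta+(x,0),z).$$

By (2.7), the generator of the flow is $o(1)$-close to a constant multiple of $J$ on a fixed strip. By Lemma 6, the flow is not UH at points of $\Sigma=\sigma(\hat H)\cap[-a,a]$. So (N) holds on $\Sigma$ for small $\delta$. With $m_0=\lceil1/\delta\rceil$, (2.7) and Cauchy's estimates give $\mathsf P_m=\delta\tau m/\nu+o(1)$ for $m_0\le m<2m_0$. So (M) holds too. The required smallness of $\delta$ does not depend on $e$ or $\theta$.

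*Part 1.* Apply Corollary 10 to (2.8). Real functions in $C_c^\infty$ span a dense subspace, so $\hat H$ has no singular spectrum in $[-a,a]$.

*Part 2.* Take any sequence $\delta_j\to0$, with any irrational directions and phases. Pass to a subsequence on which $\tau$ converges, with limit $\tau_\infty$. By (2.7), Lemma 8 applies to the iterates $\mathbf A_{m_0}$, with frequency $m_0\alpha$ and $\varphi(z)=\tau_\infty z/\nu$. So the cocycle is bounded for all $z\in[-a,a]$ outside a set of measure $o(1)$. By (2.6), these $z$ belong to $\Sigma$.

*Part 3.* Let $\Sigma'\subset\Sigma$ be the set of $z$ at which there is no analytic invariant section with values in $\mathbb H$. By Proposition 9(a), no point of $\Sigma'$ is a point of outer density 1 of $\Sigma'$. By Lebesgue's density theorem, $\Sigma'$ is null.

For $z\in\Sigma\setminus\Sigma'$, transport the section along the flow. This gives an analytic invariant section $m:\mathbb R^2/\Lambda\to\mathbb H$. Let $B\in SL(2,\mathbb R)$ be the upper triangular matrix with positive diagonal and $B\cdot i=m$. Then $B(\theta+te)^{-1}T_t(\theta)B(\theta)$ fixes $i$. So it is the rotation by $\int_0^tf(\theta+t'e)\,dt'$, for some real analytic $f$. Choose $v\neq0$ with $Jv=iv$, and put
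$$u=\mathbf u^\theta B(\theta)v,\qquad U(\theta',y)=\mathbf u^{\theta'}(yn)\,B(\theta')\,v.$$
The stated formula follows from (2.4), and the decay from (2.3). Since $v$ and $\bar v$ are independent, $u$ and $\bar u$ span the solution space. ∎

**Proof of Theorem 3.** We work with $-H_{v,\alpha,x_0}$. Its cocycle is
$$\mathbf A(x,z)=\begin{pmatrix}-z-v(x_0+x)&-1\\1&0\end{pmatrix}.$$
Here $\mathsf P_1=\operatorname{diag}(1,0)$ and $\mathsf P_2>0$, so (M) holds with $m_0=2$. The standard formula for the Green function shows that the Stieltjes transform of the spectral measure of $\delta_0$ is $\frac12\mathcal M_{11}$, up to a fixed sign. Both (M) and the form of this representation survive real analytic conjugacies that do not depend on $z$. It therefore suffices to obtain (N), after such a conjugacy, at each almost reducible $z_0$ in the spectrum.

At such a point the cocycle is not UH, so the limiting constant is not hyperbolic. A parabolic matrix can be conjugated arbitrarily close to $\pm1$. Hence we may assume that conjugates $\tilde A$ of $\mathbf A(\cdot,z_0)$ converge to a rotation $R_\varphi$ on a fixed strip.

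We embed these conjugates in flows; compare [YZ]. Set
$$\mathcal N(x,t)=\sum_{m\in\mathbb Z}e^{-(t-m)^2}\tilde A_m(x)^{-1}R_{(m-t)\varphi}.$$
Then $\mathcal N(x,t+1)=\tilde A(x)^{-1}\mathcal N(x+\alpha,t)$, and $\mathcal N\to\Theta(t)R_{-t\varphi}$. Divide $\mathcal N$ by $\sqrt{\det\mathcal N}$, as before.

The generator $-\mathcal N^{-1}\partial_t\mathcal N$ is then a $\mathbb Z^2$-periodic function of $(x+\alpha t,t)$, and it converges to $\varphi J$ on a fixed strip. Its time-one map is $\mathcal N(x+\alpha,0)^{-1}\tilde A(x)\mathcal N(x,0)$, a conjugate of $\mathbf A(\cdot,z_0)$. So (N) holds far enough along the sequence.

Corollary 10 now gives the claim for $\delta_0$. Replacing $x_0$ by $x_0+m\alpha$ gives it for every $\delta_m$, and these vectors span a dense subspace. ∎

## References

[AFK] A. Avila, B. Fayad, R. Krikorian, *A KAM scheme for SL(2,ℝ) cocycles with Liouvillean frequencies*, Geom. Funct. Anal. 21 (2011); arXiv:1001.2878.

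[AJ] A. Avila, S. Jitomirskaya, *Almost localization and almost reducibility*, J. Eur. Math. Soc. 12 (2010).

[AK] A. Avila, R. Krikorian, *Reducibility or nonuniform hyperbolicity for quasiperiodic Schrödinger cocycles*, Ann. of Math. 164 (2006).

[Av1] A. Avila, *The absolutely continuous spectrum of the almost Mathieu operator*, arXiv:0810.2965.

[Av2] A. Avila, *Almost reducibility and absolute continuity I*, arXiv:1006.0704.

[Av3] A. Avila, *KAM, Lyapunov exponents, and the spectral dichotomy for typical one-frequency Schrödinger operators*, arXiv:2307.11071.

[AW] P. Amenoagbadji, M. I. Weinstein, *Continuum honeycomb Schrödinger operators with incommensurate line defects*, arXiv:2604.16712.

[BW] A. Bols, A. H. Werner, *Absolutely continuous edge spectrum of Hall insulators on the lattice*, Ann. Henri Poincaré 23 (2022).

[Dr] A. Drouot, *Characterization of edge states in perturbed honeycomb structures*, Pure Appl. Anal. 1 (2019); arXiv:1811.08218.

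[DW] A. Drouot, M. I. Weinstein, *Edge states and the valley Hall effect*, arXiv:1910.03509.

[El] L. H. Eliasson, *Floquet solutions for the 1-dimensional quasi-periodic Schrödinger equation*, Comm. Math. Phys. 146 (1992).

[FLW1] C. L. Fefferman, J. P. Lee-Thorp, M. I. Weinstein, *Edge states in honeycomb structures*, Ann. PDE 2 (2016).

[FLW2] C. L. Fefferman, J. P. Lee-Thorp, M. I. Weinstein, *Honeycomb Schrödinger operators in the strong binding regime*, Comm. Pure Appl. Math. 71 (2018).

[FW] C. L. Fefferman, M. I. Weinstein, *Honeycomb lattice potentials and Dirac points*, J. Amer. Math. Soc. 25 (2012).

[Go] D. Gontier, *Spectral properties of periodic systems cut at an angle*, C. R. Math. 359 (2021).

[HK] R. Hempel, M. Kohlmann, *Spectral properties of grain boundaries at small angles of rotation*, J. Spectr. Theory 1 (2011).

[HY] X. Hou, J. You, *Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems*, Invent. Math. 190 (2012).

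[LWYZ] X. Li, Z. Wang, J. You, Q. Zhou, *Transfer operators, canonical center dynamics, and spectral applications for long-range operators*, arXiv:2606.29154.

[PR] A. Poltoratski, C. Remling, *Reflectionless Herglotz functions and generalized Lyapunov exponents*, arXiv:0805.4439.

[YZ] J. You, Q. Zhou, *Embedding of analytic quasi-periodic cocycles into analytic quasi-periodic linear systems and its applications*, arXiv:1202.2911.
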